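\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[a4paper, twoside=false, vmargin={2cm,3cm}, includehead]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\e}{\mathrm{e}}
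\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\st}{{\mathrm{st}}}
\newcommand{\un}{{\mathrm{un}}}
\newcommand{\er}{{\mathrm{er}}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\begin{document}

\title[The structure theorem for multiplicative functions]{An elementary proof of the structure theorem for multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frantzikinakis and Host proved that every multiplicative function of modulus at most $1$ is the sum of an approximately periodic function and a function with small Gowers norm of any prescribed degree. We give a short proof that uses neither the inverse theorem for the Gowers norms nor nilmanifolds. The tools are the Cauchy--Schwarz inequality, classical Fourier analysis, and the divergence of the sum of the reciprocals of the primes. The main step shows that if a bounded function has small $U^k$-norm, then its dual function of order $k+1$ is almost orthogonal to all bounded multiplicative functions. We also recover $(i)$ the strong form of the structure theorem needed in partition regularity problems, and $(ii)$ the Gowers uniformity of aperiodic multiplicative functions, among them the M\"obius function.
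\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\CM$ be the class of functions $f\colon\N\to\C$ with $|f|\leq 1$ that are \emph{multiplicative}, meaning that $f(mn)=f(m)f(n)$ for coprime $m$ and $n$. Averages of such functions along systems of linear forms are governed by the Gowers uniformity norms, so one would like to know what can keep these norms from being small. For a general bounded function the obstructions include all nilsequences. For functions in $\CM$, Frantzikinakis and Host showed that only approximately periodic obstructions occur.

\begin{theorem}[Structure theorem I {\cite[Theorem~1.1]{FH}}]\label{T:I}
Given $s\geq 2$ and $\ve>0$, there are positive integers $Q,R,N_0$, depending only on $s$ and $\ve$, with the following property. If $N\geq N_0$ and $f\in\CM$, then on $\{1,\dots,N\}$ one can write $f=f_\st+f_\un$, where $|f_\st|\leq 1$ and
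\begin{enumerate}
\item $|f_\st(n+Q)-f_\st(n)|\leq R/N$ \ for $1\leq n\leq N-Q$;
\item $\norm{f_\un}_{U^s(\Z_N)}\leq\ve$.
\end{enumerate}
\end{theorem}

The case $s=2$ is a consequence of the classical work of Daboussi and Delange \cite{DD} and K\'atai \cite{K}. The case $s=3$ was treated in \cite{FH13}. For general $s$, the proof in \cite{FH} rests on the inverse theorem of Green, Tao, and Ziegler \cite{GTZ}, on the equidistribution and factorization theorems for polynomial orbits on nilmanifolds \cite{GT12a}, and on a long study of pairs of dilates of such an orbit. Later work has extended the theorem to number fields \cite{S}, and has given quantitative estimates for the correlation of multiplicative functions with nilsequences \cite{Mat,HW}. As far as we know, all previous proofs of Theorem~\ref{T:I} go through the inverse theorem and nilsequences, as do the proofs that the M\"obius function is Gowers uniform of every degree \cite{GT10,GT12b,GTZ,TT}.

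In this article we prove Theorem~\ref{T:I}, and its stronger variants, without these tools. Beyond the basic properties of the Fourier transform and of the Gowers norms, we quote only a standard iterated Cauchy--Schwarz inequality, stated as \eqref{E:box} below, and the fact that $\sum_p 1/p=+\infty$.

\subsection*{The method}
Every function $u$ correlates with its own dual function $D_{k+1}u$, to an extent measured exactly by its $U^{k+1}$-norm. We work with this dual function and never replace it by a nilsequence. Multiplicativity reduces its correlation with $f\in\CM$ to bilinear averages of $D_{k+1}u(mn)$, where $m$ ranges over a bounded interval. We estimate these by the circle method. On the major arcs they are controlled by the $U^k$-norm of $u$. On the minor arcs they are small for \emph{every} bounded $u$, because no iterated difference of the function $m\mapsto 1/m$ vanishes. This lowers the degree from $k+1$ to $k$, and by iterating we arrive at the classical case $s=2$.

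\subsection*{Relation with earlier work}
From \cite{FH} we keep the outer frame of the argument: the use of K\'atai's method, the choice of $f_\st$ as a convolution with a Fej\'er type kernel, the passage from $f$ to $f_\un$ by averaging over translates, and the energy increment that gives the strong form of the theorem. The strategy of bounding one Gowers norm by the previous one, with the help of dual functions, is modelled on the degree lowering method of Peluse and Prendiville \cite{P,PP}. Our minor arc estimate is a finitary relative of Jenvey's argument that strongly stationary systems have no irrational spectrum \cite{J}, which was adapted to multiplicative functions in \cite[Section~5]{FH18}. Dual functions and bilinear sums are also combined, without the inverse theorem, in recent work of Menon \cite{Me} on primes with digit restrictions, where the digital structure supplies the cancellation. What we believe to be new is the bilinear estimate for arbitrary dual functions, Proposition~\ref{P:bilinear}, and its consequence, Theorem~\ref{T:key}.

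\section{Precise statements of the main results}

\subsection{Gowers norms and dual functions}
Let $a$ be a complex valued function on an Abelian group $Z$, and let $\CC$ denote complex conjugation. For $h=(h_1,\dots,h_k)\in Z^k$ we put
$$
\Delta_ha(x):=\prod_{\omega\in\{0,1\}^k}\CC^{|\omega|}a(x+\omega\cdot h),
$$
where $|\omega|:=\sum_i\omega_i$ and $\omega\cdot h:=\sum_i\omega_ih_i$. Thus $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_k}$. For $u\colon\Z_N\to\C$ and $k\geq 2$, the \emph{Gowers norm} \cite{G} and the \emph{dual function} of order $k$ are given by
$$
\norm u_{U^k}^{2^k}:=\E_{x\in\Z_N}\E_{h\in\Z_N^k}\Delta_hu(x),\qquad
D_ku(x):=\E_{h\in\Z_N^k}\prod_{\omega\neq 0}\CC^{|\omega|}u(x+\omega\cdot h).
$$
The operator $D_k$ commutes with translations, and we have
\begin{equation}\label{E:basic}
\norm u_{U^k}^{2^k}=\E_{x\in\Z_N}u(x)\,D_ku(x),\qquad
\norm u_{U^2}^4=\sum_{\xi\in\Z_N}|\wh u(\xi)|^4,
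\end{equation}
where $\wh u(\xi):=\E_{x\in\Z_N}u(x)\,\e(-x\xi/N)$.

\subsection{The structure theorems}
Given $f\in\CM$ and $1\leq L\leq N$, we write $f_L$ for the function on $\Z_N$ that agrees with $f\cdot\one_{[L]}$ on $[N]$. Our $L$ and $N$ correspond to $N$ and $\widetilde N$ in \cite{FH}, but we do not require $N$ to be prime or comparable with $L$.

A \emph{kernel} is a function $\phi\colon\Z_N\to[0,+\infty)$ with mean $1$, and convolution is defined by $a*\phi(x):=\E_{y\in\Z_N}a(x-y)\phi(y)$. In Section~\ref{SS:kernels} we construct an explicit kernel $\phi_Q$ for every $Q\in\N$ with $2Q^2\leq N$. The next result corresponds to \cite[Theorem~8.1]{FH}. It gives Theorem~\ref{T:I} on taking $Q:=Q_0$ and $L:=N$.

\begin{theorem}[Structure theorem I$'$]\label{T:I'}
Given $s\geq2$ and $\ve>0$, there is $Q_0:=Q_0(s,\ve)\in\N$ with the following property. Let $Q$ be a positive multiple of $Q_0$, and let $R:=13Q^4$ and $N\geq 2Q^2$. For $f\in\CM$ and $L\leq N$, put $f_\st:=f_L*\phi_Q$ and $f_\un:=f_L-f_\st$. Then $|f_\st|\leq1$, and
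\begin{enumerate}
\item $|f_\st(x+Q)-f_\st(x)|\leq R/N$ for all $x\in\Z_N$;
\item if $\wh{f_\st}(\xi)\neq0$, then $\norm{\xi/N-b/Q}\leq R/N$ for some $b\in\{0,\dots,Q-1\}$;
\item $\norm{f_\un}_{U^s}\leq\ve$.
\end{enumerate}
\end{theorem}

For partition regularity one needs the uniform term to be small in terms of $Q$ and $R$, and one allows a third term in return. We give $\CM$ the topology of pointwise convergence.

\begin{theorem}[Structure theorem II {\cite[Theorem~2.1]{FH}}]\label{T:II}
Let $s\geq2$, $\ve>0$, and $F\colon\N\times\N\times\R^+\to\R^+$. There are $C$ and $N_0$, depending only on $s,\ve,F$, with the following property. For every Borel probability measure $\nu$ on $\CM$, every $N\geq N_0$, and every $L\leq N$, there are positive integers $Q,R\leq C$ and kernels $\psi_1,\psi_2$ on $\Z_N$ such that the decompositions
$$
f_L=f_\st+f_\un+f_\er,\qquad f_\st:=f_L*\psi_1,\qquad f_\er:=f_L*(\psi_2-\psi_1),\qquad f\in\CM,
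$$
satisfy Properties {\rm(i)} and {\rm(ii)} of Theorem~\ref{T:I'}, together with
$$
\sup_{f\in\CM}\norm{f_\un}_{U^s}\leq\frac1{F(Q,R,\ve)}
\quad\text{ and }\quad
\int_\CM\E_{x\in\Z_N}|f_\er(x)|\,d\nu(f)\leq\ve.
$$
\end{theorem}

\begin{remark}
The integers $Q$ and $R$ may vary with $\nu$, $N$, and $L$, while their upper bound does not. This is the form in which the result is proved and applied in \cite[Sections~8.10 and~10.6]{FH}.
\end{remark}

\subsection{Aperiodic multiplicative functions}
We call $f\in\CM$ \emph{aperiodic} if its mean value along each infinite arithmetic progression is $0$. The M\"obius and Liouville functions are examples, by the prime number theorem in arithmetic progressions.

\begin{corollary}[{\cite[Theorem~2.5]{FH}}]\label{C:aperiodic}
If $f\in\CM$ is aperiodic and $s\geq2$, then
$$
\lim_{N\to+\infty}\ \max_{L\leq N}\,\norm{f_L}_{U^s(\Z_N)}=0.
$$
\end{corollary}

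\subsection{Structure of the article}
Section~\ref{S:Fourier} contains the number theoretic input, the kernels, and the case $s=2$. Section~\ref{S:dual} contains the new estimate, which replaces the nilmanifold theory of \cite{FH}. The structure theorems are deduced in Section~\ref{S:structure}, and Corollary~\ref{C:aperiodic} in Section~\ref{S:aperiodic}.

\subsection{Notation and conventions}
We write $[N]:=\{1,\dots,N\}$, $\Z_N:=\Z/N\Z$, $\T:=\R/\Z$, and $\e(\alpha):=e^{2\pi i\alpha}$. The distance from $\alpha$ to $\Z$ is $\norm\alpha$. Functions on $\Z_N$ are also viewed as periodic functions on $\Z$. The symbol $\E$ denotes an average over a finite set, intervals are non-empty intervals of integers, and $p$ is always a prime. A function is \emph{$1$-bounded} if its modulus is at most $1$. For $K,M\in\N$ we define the \emph{major arcs}
$$
\fM(K,M):=\{\alpha\in\T\colon \norm{q\alpha}\leq K/M\text{ for some }q\in[K]\}.
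$$
This set has measure at most $2K^2/M$.

\section{Fourier analysis of multiplicative functions}\label{S:Fourier}

\subsection{An orthogonality criterion}
We use a variant of K\'atai's criterion \cite{K} in which the small variable runs over all the integers of an interval. Forgetting that this variable is prime is harmless, since our bilinear estimates save a power of the length of the interval.

\begin{definition}
For $a\colon\Z_N\to\C$, an interval $I\subset\N$, and $M\in\N$, let
$$
T(a;I,M):=\sup_g\ \E_{m\in I}\bigl|\E_{n\in[M]}\,g(n)\,a(mn)\bigr|,
$$
where $g\colon\Z\to\C$ ranges over the $1$-bounded functions supported on $[M]$.
\end{definition}

\begin{lemma}[Orthogonality criterion]\label{L:Katai}
For all $c,C,\ve>0$ there is $X\in\N$ with the following property. Suppose that $N\geq X^2$, that $a\colon\Z_N\to\C$ is $1$-bounded, and that
$$
T(a;I,M)\leq C|I|^{-c}\quad\text{for every interval $I\subset[X]$ and every integer $M\geq N/X$.}
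$$
Then $|\E_{x\in\Z_N}f_L(x)\,a(x)|\leq\ve$ for all $f\in\CM$ and $L\leq N$.
\end{lemma}

\begin{proof}
We take $X:=J^2$ for a large integer $J$. Let $A:=\sum_{p<X}1/p$, and let $\varpi(n)$ count the primes $p<X$ that divide $n$. The means of $\varpi$ and $\varpi^2$ on $[N]$ are at least $A-X/N$ and at most $A^2+A$ respectively, so
$$
\E_{n\in[N]}(\varpi(n)-A)^2\leq A+2AX/N\leq 2A.
$$
We use this and the Cauchy--Schwarz inequality to replace $A$ by $\varpi$, and then recall that $f(pn)=f(p)f(n)$ unless $p\mid n$. This gives
\begin{align}
A\,\bigl|\E_{x\in\Z_N}f_L(x)\,a(x)\bigr|
&\leq\sqrt{2A}+\frac1N\sum_{p<X}\Bigl|\sum_{n\leq L/p}f(pn)\,a(pn)\Bigr|\notag\\
&\leq\sqrt{2A}+\sum_p\frac2{p^2}+\frac1N\sum_{m<X}\Bigl|\sum_{n\leq L/m}f(n)\,a(mn)\Bigr|.\label{E:TK}
\end{align}
Split the range of $m$ into the intervals $I_j:=[j^2,(j+1)^2)$, $1\leq j<J$, and note that $|I_j|\leq 3j$. For $m\in I_j$, extending the inner sum to $n\leq L/j^2$ adds at most $2N/j^3+1\leq3N/j^3$ terms. Let $M_j:=\lceil N/j^2\rceil$, so that $N/X\leq M_j\leq 2N/j^2$. Taking $g:=f\cdot\one_{[1,L/j^2]}$ in the definition of $T$, we find that $I_j$ contributes at most
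$$
\frac{3j}N\Bigl(M_j\,T(a;I_j,M_j)+\frac{3N}{j^3}\Bigr)\leq\frac{6C}{j^{1+c}}+\frac9{j^2}
$$
to the last term of \eqref{E:TK}. These bounds are summable. Hence
$$
|\E_{x\in\Z_N}f_L(x)\,a(x)|\leq\frac{\sqrt{2A}+O_{c,C}(1)}A,
$$
and the result follows because $A\to+\infty$ as $J\to+\infty$.
\end{proof}

\subsection{Large Fourier coefficients}
The first consequence is the classical fact that these occur only on the major arcs.

\begin{corollary}\label{C:Daboussi}
For every $\theta>0$ there is $K\in\N$ such that, whenever $N\geq K$, $f\in\CM$, $L\leq N$, and $\xi/N\notin\fM(K,N)$, we have $|\wh{f_L}(\xi)|\leq\theta$.
\end{corollary}

\begin{proof}
Let $X$ be given by Lemma~\ref{L:Katai} for $(c,C,\ve):=(1/2,2,\theta)$, and let $K:=X^2$. Put $\alpha:=\xi/N$ and $a(x):=\e(-x\alpha)$. For $I\subset[X]$ and $M\geq N/X$, we have $M\norm{q\alpha}\geq X$ for all $q\in[X]$. We replace the absolute values in the definition of $T$ by unimodular coefficients and apply the Cauchy--Schwarz inequality in $n$, obtaining
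$$
T(a;I,M)^2\leq\E_{m,m'\in I}\bigl|\E_{n\in[M]}\e((m-m')n\alpha)\bigr|
\leq\frac1{|I|}+\max_{q\in[X]}\frac1{2M\norm{q\alpha}}\leq\frac2{|I|}.
$$
So Lemma~\ref{L:Katai} applies to $a$.
\end{proof}

\subsection{The kernels}\label{SS:kernels}
For $Q\in\N$ and $N\geq2Q^2$, define on $\Z_N$
$$
\phi_Q(x):=\sum_{y\in\Z_N\colon Qy=x}\frac1{Q^2}\Bigl|\sum_{j\in[Q^2]}\e(jy/N)\Bigr|^2.
$$
Expanding the square shows that $Q^2\wh{\phi_Q}(\xi)$ is the number of pairs $j,j'\in[Q^2]$ with $j-j'\equiv Q\xi \pmod N$. Therefore
\begin{equation}\label{E:phihat}
\wh{\phi_Q}(\xi)=\max\Bigl\{0,\ 1-\frac N{Q^2}\Bigl\lVert\frac{Q\xi}N\Bigr\rVert\Bigr\}.
\end{equation}
In particular, $\phi_Q$ is a kernel.

\begin{lemma}\label{L:kernel}
Let $N\geq2Q^2$.
\begin{enumerate}
\item If $\wh{\phi_Q}(\xi)\neq0$, then $\norm{\xi/N-b/Q}<Q/N$ for some $b\in\{0,\dots,Q-1\}$. There are at most $2Q^2$ such $\xi$.
\item If $a\colon\Z_N\to\C$ is $1$-bounded, then so is $a*\phi_Q$, and
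$$
|a*\phi_Q(x+Q)-a*\phi_Q(x)|\leq 13Q^4/N\quad\text{for all }x\in\Z_N.
$$
\item If $Q\mid Q'$ and $N\geq2Q'^2$, then $0\leq\wh{\phi_Q}\leq\wh{\phi_{Q'}}\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E:phihat}, the non-zero coefficients have $\norm{Q\xi/N}<Q^2/N$, which gives (i). The function $a*\phi_Q$ is an average of translates of $a$, so it is $1$-bounded. By Fourier inversion, the difference in (ii) is at most the sum of $2\pi\norm{Q\xi/N}$ over the frequencies in (i), and this sum is at most $4\pi Q^4/N$. Part (iii) follows from \eqref{E:phihat} and the inequality $\norm{Q'\alpha}\leq(Q'/Q)\norm{Q\alpha}$.
\end{proof}

\subsection{The $U^2$-structure theorem}

\begin{proposition}\label{P:U2}
For every $\theta>0$ there is $Q_*\in\N$ such that
$$
\norm{f_L-f_L*\phi_Q}_{U^2}\leq\theta
$$
for all positive multiples $Q$ of $Q_*$ and all $N\geq2Q^2$, $f\in\CM$, and $L\leq N$.
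\end{proposition}

\begin{proof}
Let $K$ be given by Corollary~\ref{C:Daboussi} for $\theta^2$, and let $Q_*$ be a multiple of $K!$ with $Q_*\geq K/\theta^2$. The function $u:=f_L-f_L*\phi_Q$ has $\wh u=(1-\wh{\phi_Q})\wh{f_L}$. If $\xi/N\in\fM(K,N)$, then $\norm{Q\xi/N}\leq QK/N$, and so $1-\wh{\phi_Q}(\xi)\leq K/Q\leq\theta^2$. For the other $\xi$ we have $|\wh{f_L}(\xi)|\leq\theta^2$. Thus $|\wh u|\leq\theta^2$ everywhere. Since also $|\wh u|\leq|\wh{f_L}|$, we get from \eqref{E:basic} and Parseval's identity that $\norm u_{U^2}^4\leq\theta^4\sum_\xi|\wh{f_L}(\xi)|^2\leq\theta^4$.
\end{proof}

\section{Dual functions: the discorrelation estimate}\label{S:dual}

The purpose of this section is to prove the following result, in which no arithmetic assumption is made on $u$.

\begin{theorem}[Discorrelation with dual functions]\label{T:key}
For all $k\geq2$ and $\ve>0$ there are $\eta>0$ and $N_0$ with the following property. If $N\geq N_0$ and $u\colon\Z_N\to\C$ is $1$-bounded with $\norm u_{U^k}\leq\eta$, then
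$$
\bigl|\E_{x\in\Z_N}f_L(x)\,D_{k+1}u(x)\bigr|\leq\ve\quad\text{for all $f\in\CM$ and $L\leq N$.}
$$
\end{theorem}

Throughout the section $k\geq2$ is fixed, $d:=2^{k-1}$, and implied constants depend only on $k$. The theorem will follow from Lemma~\ref{L:Katai} and the next estimate.

\begin{proposition}[Bilinear estimate]\label{P:bilinear}
Let $N,X,M\in\N$ with $M\geq N/X$, let $I\subset[X]$ be an interval, and let $u\colon\Z_N\to\C$ be $1$-bounded. Then
$$
T(D_{k+1}u;I,M)^{2^k}\ll|I|^{-1/2^d}+X^{2^{d+1}+k}\,\norm u_{U^k}.
$$
\end{proposition}

\subsection{Main ideas of the proof}
Suppose that a single function $g(n)$ correlates with $D_{k+1}u(mn)$ for many $m\in I$. After differentiating $k-1$ times, we expect that for many $h$ there is a frequency $\alpha$, \emph{independent of $m$}, such that $\Delta_{mh}u$ has a component $w_m$ with
$$
w_m(x+m)\approx\e(-\alpha)\,w_m(x).
$$
Informally, $w_m$ has frequency $-\alpha/m$. On the other hand, $\Delta_{mh}u(x)$ is a product of $d$ functions of the form $u_i(x+\lambda_im)$, and $d$ applications of the Cauchy--Schwarz inequality remove all of them. What remains says that the frequency of $w_m$ often has vanishing $d$-th differences in $m$. The differences of $1/m$ are non-zero rationals of bounded height, so $\alpha$ must lie on a major arc. There are essentially boundedly many such $\alpha$, and a frequency that does not depend on $h$ is detected by the $U^k$-norm.

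We now give the proof. Fix $N,X,M,I,u$ as in Proposition~\ref{P:bilinear}, and let $\CH:=\{-M,\dots,M\}^{k-1}$. For $z\in\Z_N^k$, $h\in\CH$, and $\alpha\in\T$, put
$$
G(z):=\E_{x\in\Z_N}\Delta_zu(x),\qquad
B(h,\alpha):=\E_{m\in I}\,\E_{|t|\leq M}\,G(mh,mt)\,\e(t\alpha).
$$

We will twice use the \emph{box inequality}; see for instance \cite[Appendix~B]{GT10}. Let $A_1,\dots,A_k$ be finite non-empty sets, and let $V,b_1,\dots,b_k$ be functions on $A:=A_1\times\dots\times A_k$. If each $b_i$ is $1$-bounded and independent of the $i$-th coordinate, then
\begin{equation}\label{E:box}
\Bigl|\E_{z\in A}V(z)\prod_{i=1}^kb_i(z)\Bigr|^{2^k}\leq
\E_{z^{(0)},z^{(1)}\in A}\prod_{\omega\in\{0,1\}^k}\CC^{|\omega|}V\bigl(z_1^{(\omega_1)},\dots,z_k^{(\omega_k)}\bigr).
\end{equation}
It is proved by one application of the Cauchy--Schwarz inequality for each coordinate.

\subsection{Reduction to an exponential sum}

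\begin{lemma}\label{L:reduction}
For every $K\in\N$ we have
$$
T(D_{k+1}u;I,M)^{2^k}\ll\sup_{h\in\CH,\ \alpha\notin\fM(K,M)}|B(h,\alpha)|+K^2\sup_{\alpha\in\T}\E_{h\in\CH}|B(h,\alpha)|,
$$
where an empty supremum is $0$.
\end{lemma}

\begin{proof}
Let $g$ be $1$-bounded and supported on $[M]$. Fix $m\in I$, and put
$$
S_m:=\E_{n\in[M]}\,g(n)\,D_{k+1}u(mn),\qquad v_y(n):=g(n)\,\overline{u(mn+y)}\quad(y\in\Z_N,\ n\in\Z).
$$
Separating the last variable in the definition of the dual function gives
$$
D_{k+1}u(x)=\E_{y\in\Z_N}\overline{u(x+y)}\;\E_{r\in\Z_N^k}\prod_{\omega\in\{0,1\}^k\setminus\{0\}}\CC^{|\omega|}\Delta_yu(x+\omega\cdot r).
$$
Take $x:=mn$ with $n=n_1+\dots+n_k$, and replace each $r_i$ by $r_i-mn_i$. The factor indexed by $\omega$ then no longer depends on $n_i$ when $\omega_i=1$. Hence
\begin{equation}\label{E:split}
g(n)\,D_{k+1}u(mn)=\E_{y,r}\;v_y(n_1+\dots+n_k)\prod_{i=1}^kb_{i,y,r}(n_1,\dots,n_k),
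\end{equation}
where $b_{i,y,r}$ is $1$-bounded and independent of $n_i$.

We average \eqref{E:split} over $n_1,\dots,n_{k-1}\in[M]$ and $-(k-1)M<n_k\leq M$. For fixed $n_1,\dots,n_{k-1}$, the sum $n$ runs over an interval of length $kM$ that contains $[M]$. So the left side averages to $S_m/k$. Note that every $\Delta_hv_y$ is supported on $[M]$. By H\"older's inequality and \eqref{E:box},
$$
\Bigl|\frac{S_m}k\Bigr|^{2^k}\leq\E_y\,\E_{h^{(0)},h^{(1)}\in[M]^{k-1}}\Bigl|\frac1{kM}\sum_{n\in\Z}\Delta_{h^{(1)}-h^{(0)}}v_y(n)\Bigr|^2.
$$
Each $h\in\CH$ arises as $h^{(1)}-h^{(0)}$ at most $M^{k-1}$ times. Expanding the square and then averaging over $y$, we obtain
\begin{equation}\label{E:Sm}
|S_m|^{2^k}\ll\E_{h\in\CH}\E_y\Bigl|\frac1M\sum_{n\in\Z}\Delta_hv_y(n)\Bigr|^2
=\E_{h\in\CH}\frac1{M^2}\sum_{|t|\leq M}\overline{G(mh,mt)}\sum_{n\in\Z}\Delta_{(h,t)}g(n).
\end{equation}
Now let
$$
\rho_h(\alpha):=\frac1M\Bigl|\sum_{n\in\Z}\Delta_hg(n)\,\e(-n\alpha)\Bigr|^2.
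$$
This function does not depend on $m$, and it satisfies
$$
0\leq\rho_h\leq M,\qquad\int_\T\rho_h(\alpha)\,d\alpha\leq1,\qquad
\frac1M\sum_{n\in\Z}\Delta_{(h,t)}g(n)=\int_\T\rho_h(\alpha)\,\e(-t\alpha)\,d\alpha.
$$
We insert the last identity in \eqref{E:Sm} and average over $m\in I$. By H\"older's inequality,
$$
\bigl(\E_{m\in I}|S_m|\bigr)^{2^k}\ll\E_{h\in\CH}\int_\T\rho_h(\alpha)\,|B(h,\alpha)|\,d\alpha.
$$
Outside $\fM(K,M)$ we use that $\int\rho_h\leq1$. On $\fM(K,M)$, which has measure at most $2K^2/M$, we use that $\rho_h\leq M$. This gives the two terms in the statement.
\end{proof}

\subsection{The minor arcs}

\begin{lemma}\label{L:minor}
Let $K:=2^dX^{2^d}$. If $\alpha\notin\fM(K,M)$, then $|B(h,\alpha)|\ll|I|^{-1/2^d}$ for all $h\in\CH$.
\end{lemma}

\begin{proof}
Let $H:=|I|$. For functions $W$ on $\Z\times\Z_N$ that are supported on $I\times\Z_N$, we write $\Lambda(W):=\E_{m\in I}\E_{x\in\Z_N}W(m,x)$. Define
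$$
w(m,x):=\one_I(m)\,\E_{|t|\leq M}\,\overline{\Delta_{mh}u(x+mt)}\,\e(t\alpha).
$$
This function is $1$-bounded. Shifting $t$ by one shows that $|w(m,x+m)-\e(-\alpha)w(m,x)|\leq1/M$, and hence
\begin{equation}\label{E:eigen}
|w(m,x+jm)-\e(-j\alpha)\,w(m,x)|\leq j/M\quad\text{for all }j\in\N.
\end{equation}
By definition, $B(h,\alpha)$ is the average of $w(m,x)\,\Delta_{mh}u(x)$ over $I\times\Z_N$. Listing the $d$ integers $\omega\cdot h$, $\omega\in\{0,1\}^{k-1}$, as $\lambda_1,\dots,\lambda_d$, we can therefore write
$$
B(h,\alpha)=\Lambda(w\,b_1\cdots b_d),\qquad b_i(m,x):=u_i(x+\lambda_im),
$$
where each $u_i$ is $u$ or $\overline u$. The function $b_i$ is invariant under translation by $\bv_i:=(1,-\lambda_i)$.

\smallskip
\emph{Step 1: Removing the functions $b_i$.}
Let $b$ be $1$-bounded and invariant under translation by $\bv:=(1,-\lambda)$, and let $W$ be supported on $I\times\Z_N$. The change of variables $x\mapsto x-\lambda m$ gives
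$\Lambda(Wb)=\E_x\,b(0,x)\,\E_{m\in I}W(m,x-\lambda m)$. By the Cauchy--Schwarz inequality,
$$
|\Lambda(Wb)|^2\leq\E_x\bigl|\E_{m\in I}W(m,x-\lambda m)\bigr|^2
=\frac1H\sum_{|l|<H}\Lambda(\Delta_{l\bv}W)\leq2\,\E_{|l|<H}|\Lambda(\Delta_{l\bv}W)|.
$$
The operator $\Delta_{l\bv}$ respects products. It also preserves $1$-boundedness, the support condition, and invariance under each $\bv_i$. So we may apply this estimate with $\bv_1,\dots,\bv_d$ in turn, and with H\"older's inequality we get
\begin{equation}\label{E:CS}
|B(h,\alpha)|^{2^d}\ll\E_{|l_1|,\dots,|l_d|<H}\bigl|\Lambda\bigl(\Delta_{(l_1\bv_1,\dots,l_d\bv_d)}w\bigr)\bigr|.
\end{equation}

\smallskip
\emph{Step 2: Comparing frequencies.}
The tuples $l=(l_1,\dots,l_d)$ with a zero coordinate contribute at most $d/H$ to the average in \eqref{E:CS}. Fix any other tuple $l$, and fix $m\in I$. It suffices to show that the function $W(x):=\Delta_{(l_1\bv_1,\dots,l_d\bv_d)}w(m,x)$ satisfies $|\E_xW(x)|\leq1/H$. We have
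$$
W(x)=\prod_{\omega\in\{0,1\}^d}\CC^{|\omega|}w(m_\omega,x+x_\omega),\qquad m_\omega:=m+\omega\cdot l,
$$
for certain integers $x_\omega$ that do not depend on $x$. We may assume that all the $m_\omega$ lie in $I$, as otherwise $W=0$. Put
$$
P:=\prod_\omega m_\omega,\qquad q:=\sum_\omega(-1)^{|\omega|}\frac P{m_\omega}\in\Z.
$$
Then $|q|\leq\sum_\omega P/m_\omega\leq K/X$. Moreover $q\neq0$, because
$$
\frac qP=\int_0^1\sum_\omega(-1)^{|\omega|}z^{m_\omega-1}\,dz=\int_0^1z^{m-1}\prod_{i=1}^d(1-z^{l_i})\,dz,
$$
and the last integrand has no zero with $0<z<1$. Since $\alpha\notin\fM(K,M)$, it follows that $|1-\e(-q\alpha)|\geq\norm{q\alpha}>K/M$.

Applying \eqref{E:eigen} to each factor of $W$, with $j:=P/m_\omega$, we get
$$
|W(x+P)-\e(-q\alpha)\,W(x)|\leq\sum_\omega\frac P{m_\omega M}\leq\frac K{XM}.
$$
We average this over $x\in\Z_N$ and find that $|1-\e(-q\alpha)|\,|\E_xW(x)|\leq K/(XM)$. Hence $|\E_xW(x)|\leq1/X\leq1/H$, as required.
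\end{proof}

\subsection{The major arcs}
The next bound holds at every frequency. It is the step that requires $k\geq2$.

\begin{lemma}\label{L:major}
For every $\alpha\in\T$ we have $\E_{h\in\CH}|B(h,\alpha)|\leq(2X)^k\norm u_{U^k}$.
\end{lemma}

\begin{proof}
By the triangle inequality, it is enough to prove this bound for
$$
S:=\E_{h\in\CH}\,\E_{|t|\leq M}\,b(h)\,\e(t\alpha)\,G(mh,mt),
$$
where $m\in I$ and the $1$-bounded function $b$ are arbitrary. As $t$ runs over $\{-M,\dots,M\}$, the integer $mt$ falls in any given class modulo $N$ at most $2mM/N+1$ times. This is a proportion of at most $m/N+1/M\leq2X/N$ of the values of $t$. The same holds for each coordinate of $mh$. Grouping the terms by the class $z\in\Z_N^k$ of $(mh,mt)$, we get
$$
S=(2X)^k\,\E_{x\in\Z_N}\E_{z\in\Z_N^k}\,b'(z_1,\dots,z_{k-1})\,b''(z_k)\,\Delta_zu(x)
$$
for some $1$-bounded functions $b'$ and $b''$.

Fix $x$, and let $V(z):=\CC^ku(x+z_1+\dots+z_k)$. Every other factor of $\Delta_zu(x)$ is independent of some $z_i$. So is $b'$, and so is $b''$ because $k\geq2$. For this $V$ the right side of \eqref{E:box} equals $\norm u_{U^k}^{2^k}$. Hence the average over $z$ has modulus at most $\norm u_{U^k}$.
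\end{proof}

\subsection{End of the proof}
Proposition~\ref{P:bilinear} follows by inserting Lemmas~\ref{L:minor} and~\ref{L:major} in Lemma~\ref{L:reduction}, with $K:=2^dX^{2^d}$.

\begin{proof}[Proof of Theorem~\ref{T:key}]
Let $c:=2^{-k-d}$. By Proposition~\ref{P:bilinear} there is $C:=C(k)$ such that, for every $X\in\N$, the condition $\norm u_{U^k}\leq X^{-2^{d+1}-k-1}$ implies that
$$
T(D_{k+1}u;I,M)\leq C|I|^{-c}\quad\text{for all intervals $I\subset[X]$ and all $M\geq N/X$.}
$$
Let $X$ be given by Lemma~\ref{L:Katai} for $c,C,\ve$, and take $\eta:=X^{-2^{d+1}-k-1}$ and $N_0:=X^2$. The function $D_{k+1}u$ is $1$-bounded, so that lemma gives the conclusion.
\end{proof}

\section{The $U^s$-structure theorems}\label{S:structure}

\subsection{Lowering the degree}
The following statement holds for arbitrary kernels, and so applies equally to those used in \cite{FH}.

\begin{proposition}\label{P:lowering}
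For all $s\geq2$ and $\ve>0$ there are $\theta>0$ and $N_0$ with the following property. If $N\geq N_0$, $f\in\CM$, $L\leq N$, and $\phi$ is a kernel on $\Z_N$, then
$$
\norm{f_L-f_L*\phi}_{U^2}\leq\theta\quad\text{ implies }\quad\norm{f_L-f_L*\phi}_{U^s}\leq\ve.
$$
\end{proposition}

\begin{proof}
We use induction on $s$, the case $s=2$ being trivial. Suppose that the result holds for $s=k\geq2$. The function $u:=\frac12(f_L-f_L*\phi)$ is $1$-bounded. It equals $f_L*\psi$, where $\psi:=\frac12(N\one_{\{0\}}-\phi)$ satisfies $\E_y|\psi(y)|\leq1$. Writing $u_y(x):=u(x+y)$, we get from \eqref{E:basic} that
$$
\norm u_{U^{k+1}}^{2^{k+1}}=\E_y\,\psi(y)\,\E_x\,f_L(x)\,D_{k+1}u(x+y)
\leq\max_{y\in\Z_N}\bigl|\E_x\,f_L(x)\,D_{k+1}u_y(x)\bigr|.
$$
Let $\eta$ be given by Theorem~\ref{T:key} with $(\ve/2)^{2^{k+1}}$ in place of $\ve$. By the induction hypothesis, if $\theta$ is small enough and $N$ is large enough in terms of $k$ and $\ve$, then $\norm{u_y}_{U^k}=\norm u_{U^k}\leq\eta$ for all $y$. For large $N$, Theorem~\ref{T:key} now gives $\norm u_{U^{k+1}}\leq\ve/2$, which is the result for $s=k+1$.
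\end{proof}

\subsection{Proof of Theorems~\ref{T:I} and~\ref{T:I'}}
Let $\theta$ and $N_0$ be given by Proposition~\ref{P:lowering}, and let $Q_*$ be given by Proposition~\ref{P:U2} for this $\theta$. Take for $Q_0$ a multiple of $Q_*$ with $Q_0\geq N_0$. The two propositions together give Property (iii) of Theorem~\ref{T:I'}. The bound $|f_\st|\leq1$ and Properties (i) and (ii) follow from Lemma~\ref{L:kernel}. This proves Theorem~\ref{T:I'}, and Theorem~\ref{T:I} is the case $Q=Q_0$, $L=N$.\qed

\subsection{Proof of Theorem~\ref{T:II}}
We follow the energy increment of \cite[Section~8.10]{FH}. With $Q_0(\cdot,\cdot)$ as in Theorem~\ref{T:I'}, define
$$
Q_1:=1,\qquad R_i:=13Q_i^4,\qquad Q_{i+1}:=Q_i\cdot Q_0\bigl(s,1/F(Q_i,R_i,\ve)\bigr).
$$
Let $J:=\lceil\ve^{-2}\rceil$, $C:=R_J$, and $N_0:=2Q_{J+1}^2$. These depend only on $s,\ve,F$.

Suppose that $N\geq N_0$. By Part (iii) of Lemma~\ref{L:kernel}, for each $\xi$ the numbers $\wh{\phi_{Q_{i+1}}}(\xi)-\wh{\phi_{Q_i}}(\xi)$, $i\in[J]$, are non-negative and have sum at most $1$. So the sum of their squares is also at most $1$. By Parseval's identity, every $f\in\CM$ therefore satisfies
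$$
\sum_{i=1}^J\E_{x\in\Z_N}\bigl|f_L*(\phi_{Q_{i+1}}-\phi_{Q_i})(x)\bigr|^2\leq\sum_{\xi\in\Z_N}|\wh{f_L}(\xi)|^2\leq1.
$$
After integrating with respect to $\nu$, we can choose $i\in[J]$ for which the $i$-th term has integral at most $1/J\leq\ve^2$. Put
$$
Q:=Q_i,\qquad R:=R_i,\qquad\psi_1:=\phi_{Q_i},\qquad\psi_2:=\phi_{Q_{i+1}}.
$$
The bound for $f_\er$ follows from the Cauchy--Schwarz inequality. The bound for $f_\un=f_L-f_L*\phi_{Q_{i+1}}$ follows from Theorem~\ref{T:I'} and the choice of $Q_{i+1}$. Lemma~\ref{L:kernel} gives the two properties of $f_\st$.\qed

\section{Aperiodic multiplicative functions}\label{S:aperiodic}

\begin{proof}[Proof of Corollary~\ref{C:aperiodic}]
Fix $\ve>0$ and let $Q:=Q_0(s,\ve)$. Since $f$ is aperiodic, the quantity
$$
\delta_N:=\max_{0\leq b<Q}\ \max_{Y\leq N}\ \frac1N\Bigl|\sum_{n\leq Y}f(n)\,\e(-nb/Q)\Bigr|
$$
tends to $0$. If $\norm{\xi/N-b/Q}<Q/N$, then partial summation gives $|\wh{f_L}(\xi)|\leq(1+2\pi Q)\delta_N$ for all $L\leq N$. By Part (i) of Lemma~\ref{L:kernel} and Fourier inversion, $|f_L*\phi_Q|\leq2Q^2(1+2\pi Q)\delta_N$ everywhere. Theorem~\ref{T:I'} and the triangle inequality now give, for $N\geq 2Q^2$,
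$$
\max_{L\leq N}\norm{f_L}_{U^s}\leq\ve+2Q^2(1+2\pi Q)\delta_N.
$$
We conclude by letting $N\to+\infty$ and then $\ve\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{DD} H.~Daboussi, H.~Delange. Quelques propri\'et\'es des fonctions multiplicatives de module au plus \'egal \`a $1$. \emph{C. R. Acad. Sci. Paris S\'er. A} \textbf{278} (1974), 657--660.

\bibitem{FH13} N.~Frantzikinakis, B.~Host. Uniformity of multiplicative functions and partition regularity of some quadratic equations. arXiv:1303.4329.

\bibitem{FH} N.~Frantzikinakis, B.~Host. Higher order Fourier analysis of multiplicative functions and applications. \emph{J. Amer. Math. Soc.} \textbf{30} (2017), 67--157. arXiv:1403.0945.

\bibitem{FH18} N.~Frantzikinakis, B.~Host. The logarithmic Sarnak conjecture for ergodic weights. \emph{Ann. of Math.} \textbf{187} (2018), 869--931.

\bibitem{G} W.~T.~Gowers. A new proof of Szemer\'edi's theorem. \emph{Geom. Funct. Anal.} \textbf{11} (2001), 465--588.

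\bibitem{GT10} B.~Green, T.~Tao. Linear equations in primes. \emph{Ann. of Math.} \textbf{171} (2010), 1753--1850.

\bibitem{GT12a} B.~Green, T.~Tao. The quantitative behaviour of polynomial orbits on nilmanifolds. \emph{Ann. of Math.} \textbf{175} (2012), 465--540.

\bibitem{GT12b} B.~Green, T.~Tao. The M\"obius function is strongly orthogonal to nilsequences. \emph{Ann. of Math.} \textbf{175} (2012), 541--566.

\bibitem{GTZ} B.~Green, T.~Tao, T.~Ziegler. An inverse theorem for the Gowers $U^{s+1}[N]$-norm. \emph{Ann. of Math.} \textbf{176} (2012), 1231--1372.

\bibitem{HW} X.~He, M.~Wang. Discorrelation of multiplicative functions with nilsequences and its application on coefficients of automorphic $L$-functions. arXiv:2110.11699.

\bibitem{J} E.~Jenvey. Strong stationarity and de Finetti's theorem. \emph{J. Anal. Math.} \textbf{73} (1997), 1--18.

\bibitem{K} I.~K\'atai. A remark on a theorem of H.~Daboussi. \emph{Acta Math. Hungar.} \textbf{47} (1986), 223--225.

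\bibitem{Mat} L.~Matthiesen. Generalized Fourier coefficients of multiplicative functions. \emph{Algebra Number Theory} \textbf{12} (2018), 1311--1400.

\bibitem{Me} S.~Menon. Gowers uniformity of primes with sum-of-digits restrictions. arXiv:2611.37382.

\bibitem{P} S.~Peluse. On the polynomial Szemer\'edi theorem in finite fields. \emph{Duke Math. J.} \textbf{168} (2019), 749--774.

\bibitem{PP} S.~Peluse, S.~Prendiville. Quantitative bounds in the nonlinear Roth theorem. \emph{Invent. Math.} \textbf{238} (2024), 865--903.

\bibitem{S} W.~Sun. Sarnak's conjecture for nilsequences on arbitrary number fields and applications. arXiv:1902.09712.

\bibitem{TT} T.~Tao, J.~Ter\"av\"ainen. Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions. \emph{J. Eur. Math. Soc.}, DOI 10.4171/JEMS/1404. arXiv:2107.02158.

\end{thebibliography}

\end{document}
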